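\documentclass{amsart}
\usepackage[margin=1.22in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[subsection]{Definition}

\newcommand{\A}{\mathbf{A}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\mf}{\mathfrak}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\la}{\mathrm{la}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\Fl}{\mathrm{Fl}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
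\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ad}{ad}

\title{Modularity of Genus Two Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G10, 11F80; 11F46, 11G30}

\begin{document}

\begin{abstract}
We prove that every curve of genus two over~$\Q$ is automorphic, and that a curve of genus two over a totally real field is modular whenever its Jacobian~$J$ has~$\End_{\C}(J)=\Z$. Nothing is assumed about the reduction of the curve or about the Galois action on torsion points.
\end{abstract}

\maketitle

\section{Introduction}

Let~$F$ be a totally real field, and let~$C/F$ be a curve of genus two with Jacobian~$J$. The Galois representation~$H^1(C)$ has a completed $L$-function
$$\Lambda(C,s)=\Gamma_{\C}(s)^{2[F:\Q]}\prod_{v\nmid\infty}L_v(C,s).$$
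Call~$C$ \emph{automorphic} if~$\Lambda(C,s)=\Lambda(\pi,s-1/2)$ for an isobaric automorphic representation~$\pi$ of~$\GL_4(\A_F)$. Call it \emph{modular} if, in addition, $\pi$ is cuspidal and is the transfer of a Hilbert--Siegel cusp form of parallel weight two. In that case~$\Lambda(C,s)$ is entire.

Boxer, Calegari, Gee and Pilloni~\cite{BCGP} proved that~$C$ becomes automorphic over a finite extension of~$F$. A few Jacobians over~$\Q$ with~$\End_{\C}(J)=\Z$ were proved modular by computing Siegel modular forms~\cite{BPPTVY,BK}. Calegari, Chidambaram and Ghitza~\cite{CCG} found seventeen more, each ordinary at~$p=3$ or~$5$ and with~$J[p]$ induced from a real quadratic field. The strongest result known to us is~\cite[Theorem~A]{BCGP2}. It applies when~$F=\Q$, the mod-$3$ representation is surjective and is unramified at~$2$ with a restriction on Frobenius, and~$J$ has good ordinary reduction at~$3$ with distinct Frobenius eigenvalues. These conditions are known to hold for about~$12\%$ of curves~\cite[\S1]{Gee}. Our purpose is to remove all of them.

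\begin{theorem}\label{main}
Let~$C$ be a curve of genus two over a totally real field, with $\End_{\C}(J)=\Z$. Then~$C$ is modular.
\end{theorem}

\begin{theorem}\label{mainQ}
Every curve of genus two over~$\Q$ is automorphic.
\end{theorem}

The argument uses the curve, and it does not prove the modularity of abelian surfaces with arbitrary polarizations. Like~\cite{BCGP,BCGP2}, we use the endoscopic classification of automorphic representations, here for~$\GSp_4$ and for quasi-split unitary groups~\cite{GT,Mok}. See~\cite[\S1.6]{BCGP2} for its dependence on the twisted weighted fundamental lemma.

Both theorems come from repeated use of one lifting theorem. To state it, fix isomorphisms~$\C\simeq\C_\ell$ for all~$\ell$, and let~$\varepsilon$ be the cyclotomic character. Let~$K=FK_0$ with~$K_0$ imaginary quadratic, let~$\delta$ be the character of~$K/F$, and let~$\widetilde K$ be the Galois closure of~$K$ over~$\Q$. By a solvable extension we mean a tower of cyclic extensions.

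Suppose that~$X/F$ is a curve with an action of the group scheme~$\Z/n\otimes\delta$. The part~$M$ of~$H^1(X)$ on which~$\Z/n$ acts by a given character is a compatible system of representations of~$G_K$. We call~$M$ a \emph{system} if its Hodge numbers are~$(2,2)$ at every embedding of~$K$. An example is~$H^1(C)$. Put~$\rho_{M,\ell}=M_\ell(-1)$. For a complex conjugation~$c$, the form~$\langle u,v\rangle_c=u\cup cv$ is symmetric, and it identifies~$\rho_{M,\ell}^c$ with~$\rho_{M,\ell}^\vee\varepsilon^{-3}$.

We say that~$M$ is \emph{ordinary} at~$\ell$ if, at each place above~$\ell$, the representation~$\rho_{M,\ell}$ is upper triangular, with diagonal characters~$\psi_1,\dots,\psi_4$ equal to~$\varepsilon^{-1},\varepsilon^{-1},\varepsilon^{-2},\varepsilon^{-2}$ on an open subgroup of inertia. It is \emph{distinguished} if the~$\psi_i$ are distinct. A representation is \emph{strongly irreducible} if it is absolutely irreducible on every open subgroup. A mod-$\ell$ representation of~$G_K$ is \emph{ordinarily automorphic} if it comes from a regular algebraic, conjugate self-dual, cuspidal representation of~$\GL_4(\A_K)$ which is ordinary at~$\ell$.

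\begin{df}\label{large}
The reduction~$\rhobar=\rhobar_{M,\ell}$ is \emph{generic} if it is absolutely irreducible and there is a prime~$r\ne\ell$, split completely in~$K$, such that at each place above~$r$ it is unramified with Frobenius eigenvalues satisfying~$\alpha_i\neq r\alpha_j$ for~$i\ne j$. It is \emph{large} if it is generic and one of the following holds.
\begin{enumerate}
\item $\ell\ge11$, $\zeta_\ell\notin K$, and~$H=\Sp_4(\F_\ell)$ is a normal subgroup of the image.
\item $\ell=3$, $\zeta_3\notin K$, and~$\rhobar$ extends to a surjection~$G_F\to\GSp_4(\F_3)$ with cyclotomic multiplier. Here we put~$H=\Sp_4(\F_3)$.
\item $\ell=2$, and the reduction of some~$\langle\ ,\ \rangle_c$ is not alternating. The image has a normal subgroup~$H$ of odd index, which is either~$A_5$ acting on the even subsets of five letters, or~$\SL_4(\F_q)$ or~$\SU_4(\F_q)$ with~$q$ larger than an absolute constant.
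\end{enumerate}
\end{df}

\begin{theorem}\label{lift}
Suppose that~$F\neq\Q$ and that~$\ell$ splits in~$K_0$. Let~$M$ be a system which is ordinary and distinguished at~$\ell$, with~$\rho_{M,\ell}$ strongly irreducible. Suppose that~$\rhobar_{M,\ell}$ is large and ordinarily automorphic over~$KF'$, for some solvable totally real extension~$F'/F$.
\begin{enumerate}
\item There is an isobaric automorphic representation of~$\GL_4(\A_K)$, of infinitesimal character~$(\frac12,\frac12,-\frac12,-\frac12)$, whose semisimplified local parameters are those of~$M$ at almost all places, and at all places above primes other than~$\ell$ which split in~$K_0$.
\item Let~$\ell'\ne\ell$ split in~$K_0$. If~$M$ is semistable and ordinary at~$\ell'$, and~$\rhobar_{M,\ell'}$ is generic, then~$\rhobar_{M,\ell'}$ is ordinarily automorphic.
\end{enumerate}
\end{theorem}

This is proved in~\S\S\ref{sec:classical}--\ref{sec:lift}. The idea that the Sen operator detects classical forms of irregular weight is due to Pan~\cite{Pan}, and it was carried out for~$\GSp_4/\Q$ in~\cite{BCGP2}. For Hilbert modular forms see~\cite{Jiang}. We need primes that are highly ramified in~$F$. We therefore replace the comparison of Sen and Cousin maps in~\cite{BCGP2} by a matrix factorization~\cite{Eisenbud} of the Casimir relation, in the spirit of the Dirac operators of Parthasarathy and Kostant. This treats all embeddings of~$F$ at once.

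We apply Theorem~\ref{lift} to cyclic covers of~$C$ of degree~$2p$ branched at two points, where~$p$ is a large prime. Characters of order~$2$, $2p$ and~$p$ give systems with
\begin{equation}\label{chain}
M_2\equiv M_{2p}\bmod p,\qquad M_{2p}\equiv M_p\bmod 2,\qquad M_p\equiv H^1(C)\bmod p.
\end{equation}
The $2$--$3$ switch of~\cite{BCGP2} shows that~$M_2$ is automorphic modulo~$3$, and automorphy then passes from left to right. The analogous chain for an elliptic curve, with its degenerations and vanishing cycles, is the method of~\cite{OpenAI}, and it has antecedents in~\cite{Darmon}. In genus two the covers are not dihedral and the weights are irregular. The local conditions and the existence of a suitable cover over a solvable field also need new arguments, which are in~\S\S\ref{sec:covers}--\ref{sec:point}.

\section{Recognizing classical forms}\label{sec:classical}

\subsection{Completed cohomology}
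Assume that~$F\neq\Q$ and that~$\ell$ splits in~$K_0$. Let~$G/\Q$ be the similitude group of the quasi-split unitary group~$\mathrm U(2,2)$ of~$K/F$. Its Shimura variety has dimension~$d=4[F:\Q]$. Over~$\C_\ell$ we have~$G=\mathbf G_m\times\prod_\tau\GL_4$, where~$\tau$ runs over the embeddings of~$K$ above a fixed embedding of~$K_0$. The upper triangular Borel subgroup~$B=TN$ is defined over~$\Q_\ell$. Write~$T_0$, $N_0$ for the groups of integral points, $\mf g,\mf b,\mf h,\mf n$ for the Lie algebras over~$\C_\ell$, and~$\varrho$ for half the sum of the positive roots. The following weights are zero on~$\mathbf G_m$ and independent of~$\tau$:
$$o=(\tfrac12,\tfrac12,\tfrac12,\tfrac12),\qquad \lambda=(\tfrac12,\tfrac12,-\tfrac12,-\tfrac12),\qquad\kappa=(\tfrac12,-\tfrac12,\tfrac12,-\tfrac12).$$
The representation~$V=\bigotimes_\tau\wedge^2\mathrm{std}_\tau$ has lowest weight~$o-\lambda$.

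Let~$\cX$ be the limit of the toroidal compactifications of all levels, with its sheaves~$\cO^{\sm}\subset\cO^{\la}$ of smooth and locally analytic functions. Cohomology groups are taken at a fixed neat tame level unless we say otherwise. The Hodge--Tate period map goes from~$\cX$ to~$\Fl=\prod_\tau\mathrm{Gr}(2,4)$, and we omit inverse images under it from the notation.

Let~$\mf u^0\subset\cO_{\Fl}\otimes\mf g$ be the bundle of nilradicals of stabilizers, and let~$\cD_{\Fl}$ be the enveloping algebra of~$(\cO_{\Fl}\otimes\mf g)/\mf u^0$. The centre~$Z(\mf l)$ of the enveloping algebra of the Levi factor is central in~$\cD_{\Fl}$. We write~$Z(\mf g)\subset Z(\mf l)\subset\C_\ell[x]$ for the Harish-Chandra inclusions, where~$x\in\mf h^*$. We use three results of Rodr\'iguez Camargo~\cite[\S\S6--7]{RC}; see also~\cite[\S4]{BCGP2}.
\begin{enumerate}
\item[(a)] The complex~$R\Gamma(\cX,\cO^{\la})$ is that of locally analytic vectors in completed cohomology with~$\C_\ell$-coefficients.
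\item[(b)] The sheaf~$\cO^{\la}$ is a $\cD_{\Fl}$-module. The Sen operator on its cohomology is, up to sign, the Hodge cocharacter viewed in~$Z(\mf l)$.
\item[(c)] We have~$H^i(\mf g,\cO^{\la})=H^0(\mf g,\wedge^i\mf u^{0\vee}\otimes\cO^{\la})=\Omega^{i,\sm}_{\log}$. By the Hochschild--Serre spectral sequence, this gives~$R\mathcal Hom_{\cD_{\Fl}}(\cO,\cO^{\la})=\cO^{\sm}$.
\end{enumerate}
Let~$\mathcal V$ be the equivariant square root of the canonical bundle of~$\Fl$. Then~$Z(\mf l)$ acts on~$\mathcal V$ through~$\kappa$. By~(c), $R\mathcal Hom_{\cD_{\Fl}}(\mathcal V,\cO^{\la})=\omega$, the automorphic square root of the log canonical bundle. Thus~$H^i(\omega)$ is the limit over the level at~$\ell$ of classical coherent cohomology groups. These groups are defined over~$\C$, independently of~$\ell$.

Let~$\mf m$ be the maximal ideal of the spherical Hecke algebra attached to a generic~$\rhobar$. By~\cite[Theorem~1.1 and the remarks following it]{CS}, the Betti cohomology localized at~$\mf m$ is interior, torsion-free and concentrated in degree~$d$. So the completed cohomology~$\widetilde H^d_{\mf m}$ is a summand of a sum of copies of the continuous functions on an open subgroup of~$G(\Q_\ell)$. Put~$\Pi=(\widetilde H^d_{\mf m}\widehat\otimes\C_\ell)^{\la}$. The Poincar\'e lemma gives
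\begin{equation}\label{acyclic}
H^i(\mf n,\Pi\otimes A)=H^i(\mf b,\Pi\otimes A)=0\qquad(i>0)
\end{equation}
for every finite-dimensional $\mf b$-module~$A$.

\subsection{A periodic complex}
On $\mf n$-invariants, we let~$h\in\mf h^*$ denote the weight plus~$\varrho$. Define the $\C_\ell[h,x]$-module
$$Y=\Hom_{Z(\mf l)}\bigl(\C_\ell[x],(\Pi\otimes V)^{\mf n}\bigr)\quad\text{localized at }(h,x)=(o,\kappa).$$
Let~$|\cdot|^2$ be the sum of the squares of the coordinates, and put~$W=|h-o|^2-|x-\kappa|^2$. Use coordinates centred at~$(o,\kappa)$. For each~$\tau$, let~$(h',h'',x',x'')$ be either~$(h_1,h_2,x_1,x_3)$ or~$(h_3,h_4,x_2,x_4)$. Such a quadruple contributes
\begin{equation}\label{factor}
-2(x'-h')\cdot(x'-h'')+(h'+h''-x'-x'')\cdot(h'+h''-x'+x'')
\end{equation}
to~$W$, and~$\mathbf G_m$ contributes~$(h_0-x_0)\cdot(h_0+x_0)$. This writes~$W=\sum a_ib_i$, where the~$a_i,b_i$ form a system of coordinates.

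The tensor product of the $2$-periodic sequences with maps~$a_i,b_i$ is a $\Z/2$-graded free module~$\Sigma$ with an odd endomorphism of square~$W$. If~$W$ kills a module~$A$, we obtain $2$-periodic complexes~$\cT(A)=\Sigma\otimes A$ and~$\cT^\vee(A)=\Sigma^\vee\otimes A$. The~$a_i$ and~$b_i$ are null-homotopic on them. In particular, their cohomology is unchanged by localization at~$(o,\kappa)$.

For an operator~$t$ on a complex~$A$, write~$R\Gamma_tA=[A\to A[1/t]]$.

\begin{theorem}\label{compare}
Let~$\theta$ be a $\C_\ell$-valued system of Hecke eigenvalues lifting~$\mf m$. Then~$W$ kills~$Y$, and there is an element~$t\in\ker\theta$ with the following property. The sum of the two cohomology groups of~$R\Gamma_t\cT(Y)$ has a finite filtration whose graded pieces are the spaces
$$H^i(\omega)[t^\infty]\otimes(o-\varrho),\qquad 0\le i\le d,$$
each occurring at least once. It is equivariant for~$B(\Q_\ell)$ and for all Hecke operators away from~$\ell$.
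\end{theorem}

Let~$f:\mathcal B\to\Fl$ be the projection from the full flag variety. Let~$\cD$ be the analogue of~$\cD_{\Fl}$ on~$\mathcal B$; its centre is~$\C_\ell[x]$. The algebra~$\C_\ell[h]$ acts on~$\cD/\cD\mf n$ from the right, and every Weyl-invariant polynomial takes the same value at~$h$ and at~$x$ on this module. Twisting by the equivariant line bundle of weight~$\mu$ shifts~$x$ by~$\mu$. Let~$\cN$ be the twist of~$\cD/\cD\mf n$ by~$\kappa-o$. Since~$o$ is Weyl-invariant, $W$ kills~$\cN$.

\begin{lemma}\label{dirac}
We have~$\cD/\cD\mf n=\cD\otimes^L_{U(\mf n)}\C_\ell$. The two cohomology sheaves of~$\cT^\vee(\cN)$ are coherent over~$\cO_{\mathcal B}$, and they are not both zero.
\end{lemma}

\begin{proof}
Extend~$|\cdot|^2$ to a nondegenerate invariant form on~$\mf g$. The graded ring of~$\cD$ is the ring of functions on~$\widetilde{\mf g}=\{(\mf b',\xi'):\xi'\in\mf b'\}$. The symbols of~$\mf n$ cut out the subscheme~$Z$ where~$\xi'\in\mf b$. Over each Schubert cell, $Z$ has dimension~$\dim\mf b$. So these symbols form a regular sequence. This proves the first claim, and shows that~$\operatorname{gr}\cN$ is a line bundle on~$Z$.

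Now regard~$Z$ as the subscheme of the smooth variety~$\mf b\times\widetilde{\mf g}$ defined by the regular sequence~$\xi-\xi'$. Let~$h$ and~$x$ be the images of~$\xi\in\mf b$ and~$\xi'\in\mf b'$ in the Cartan algebra. The symbol of~$W$ is
$$W_0=|\xi|^2-|\xi'|^2=(\xi-\xi',\xi+\xi').$$
Near a point of~$Z$ with~$\xi\ne0$, we may take~$W_0$ as one member of the regular sequence. There~$\cO_Z$ has a finite free resolution over~$\cO/W_0$. The periodic complex of free $\cO/W_0$-modules defined by the symbols of~$\Sigma^\vee$ is exact, because~$W_0$ is not a zero divisor. It therefore stays exact after tensoring with~$\cO_Z$. So the cohomology of~$\cT^\vee(\cN)$ has characteristic variety in the zero section, and is $\cO_{\mathcal B}$-coherent.

On the open cell, $\cN$ is free over the coordinate ring of a maximal isotropic subspace for~$W$. Up to shift, $\Sigma^\vee$ is the spinor module of~$W$, so we may recompute it with~$a_i$ that define this subspace. The complex becomes a Koszul complex on the~$b_i$, which is not exact.
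\end{proof}

\begin{proof}[Proof of Theorem~\ref{compare}]
For a complex~$\mathcal M$ of $\cD$-modules, put
$$\Phi(\mathcal M)=R\Hom_{\cD_{\Fl}}(Rf_*\mathcal M,\cO^{\la}).$$
We use functorial resolutions of~$\cO^{\la}$, so that Hecke operators act on the complexes. If~$\mathcal M$ is a coherent module then~$\Phi(\mathcal M)$ is bounded, since~$\cD_{\Fl}$ has finite homological dimension and~$\cX$ has finite cohomological dimension. Let~$\mathcal P$ be the part of~$\cT^\vee(\cN)$ in degrees~$\le0$. We compute~$\Phi(\mathcal P)$ in large degrees in two ways.

First, it agrees in large degrees with~$\cT(\Phi(\cN))$. Since~$Rf_*\cD=\cD_{\Fl}\otimes_{Z(\mf l)}\C_\ell[x]$, we have
$$\Phi(\cD\otimes^L_{U(\mf g)}A)=R\Hom_{\mf g}\bigl(A,\Hom_{Z(\mf l)}(\C_\ell[x],R\Gamma(\cX,\cO^{\la}))\bigr)$$
for a $\mf g$-module~$A$. Take~$A=(U(\mf g)/U(\mf g)\mf n)\otimes V^\vee$. Then~$\cD\otimes^LA$ is filtered by the twists of~$\cD/\cD\mf n$ by the weights~$\mu$ of~$V^\vee$. On such a twist, $x-\mu$ is Weyl conjugate to~$h$. So only~$\mu=\kappa-o$, which has multiplicity one, survives localization at~$(o,\kappa)$. After this localization the display therefore computes~$\Phi(\cN)$.

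Completed cohomology is a direct sum over finitely many maximal ideals. Choose~$t_0\in\mf m$ lying in none of the others, and put~$t=t_0-\theta(t_0)$. It is invertible on the other summands. By~(a) and~\eqref{acyclic}, the localized~$H^d\Phi(\cN)$ surjects onto~$Y$, and~$t$ is bijective on the kernel and on the other cohomology groups. Hence~$W$ kills~$Y$, and~$R\Gamma_t\Phi(\mathcal P)$ agrees with~$R\Gamma_t\cT(Y)$ in large degrees.

Second, the cohomology sheaves of~$\mathcal P$ in negative degrees are $\cO_{\mathcal B}$-coherent and are killed by~$h-o$ and~$x-\kappa$. As~$\mathcal B$ is simply connected, they are sums of copies of the line bundle on which~$x=\kappa$. By Borel--Weil--Bott, $Rf_*$ of that line bundle is a shift of~$\mathcal V$. Therefore, for large~$j$, the complex~$\mathcal A=R\mathcal Hom(Rf_*\mathcal P,\cO^{\la})$ has cohomology sheaves~$\omega\otimes A_j$. Here the~$A_j$ are finite-dimensional, $2$-periodic and not all zero. The group~$G(\A_f^\ell)$ acts trivially on~$A_j$. The group~$B$ acts algebraically, with~$\mf n$ acting by zero and~$\mf h$ by~$h-\varrho$, so it acts by~$o-\varrho$.

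It remains to show that the hypercohomology spectral sequence of~$\tau_{\ge j}\mathcal A$ degenerates for large~$j$. Work in the limit over all tame levels. The group~$H^r(\cX,\cO^{\sm})$ has no $G(\A_f^\ell)$-invariants for~$r>0$. Indeed, the complex conjugate of an invariant class is a holomorphic $r$-form on the Hermitian domain. By real approximation this form is invariant under~$G(\R)^+$, so it vanishes.

The spectral sequence of~$\omega^{-1}\otimes\tau_{\ge j}\mathcal A$ is equivariant and linear over~$H^*(\cX,\cO^{\sm})$. By induction on the page, its differentials kill the invariant classes~$1\otimes A_i$, and hence vanish. Lifts of these classes give an isomorphism $\bigoplus_{i\ge j}\cO^{\sm}\otimes A_i[-i]\simeq\omega^{-1}\otimes\tau_{\ge j}\mathcal A$. Tensoring with~$\omega$ proves the degeneration.
\end{proof}

Fix~$u\in T(\Q_\ell)$, in the unitary group, which strictly contracts~$N_0$. Let~$U=\sum_{\nu\in N_0/uN_0u^{-1}}\nu u$. Let~$\mf a\subset\C_\ell[h]$ be the ideal of~$o$, and put~$Y_1=(\Pi\otimes V)^{N_0}[\mf a^\infty]$.

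\begin{lemma}\label{slope}
The map~$\cT(Y[\mf a^\infty])\to\cT(Y)$ is a quasi-isomorphism. Let~$\alpha=\alpha_0\cdot(o-\lambda)(u)$ with~$|\alpha_0|=1$. The generalized $\alpha$-eigenspace of~$U$ in~$Y_1$ has a complement on which~$U-\alpha$ is bijective. Projection to the lowest weight of~$V$ identifies it with the generalized eigenspace in~$\Pi^{N_0}$ for~$h=\lambda$ and~$U=\alpha_0$.
\end{lemma}

\begin{proof}
By~\eqref{acyclic}, $(\Pi\otimes A)^{\mf n}$ has no higher local cohomology at~$\mf a$. So the Koszul complex of~$\mf a$ on~$\cT(Y/Y[\mf a^\infty])$ is exact. Since~$\mf a$ kills the cohomology of~$\cT$, the first claim follows. It also follows that~$A\mapsto(\Pi\otimes A)^{N_0}[\mf a^\infty]$ is exact on algebraic $B$-modules.

These spaces are unions of Banach spaces on which~$U$ is compact~\cite[\S4.2]{Emerton}, which gives the complement. Finally, $U$ has norm at most one on completed cohomology. So a weight~$\mu$ of~$V$ contributes only eigenvalues of absolute value at most~$|\mu(u)|$. This is less than~$|\alpha|$ unless~$\mu$ is the lowest weight.
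\end{proof}

\section{Lifting modularity}\label{sec:lift}

We now prove Theorem~\ref{lift}. Write~$\rho=\rho_{M,\ell}$.

\subsection{Regular weight}\label{regular}
Consider conjugate self-dual deformations~$\rho_A$ of~$\rhobar$, unramified outside a fixed finite set, together with characters~$\psi_i$ of each decomposition group above~$\ell$ such that
\begin{equation}\label{ord}
\det(X-\rho_A(g))=\prod_i(X-\psi_i(g)),\qquad\prod_i(\rho_A(g_i)-\psi_i(g_i))=0.
\end{equation}
Where the~$\psi_i$ are distinct, these relations say that~$\rho_A$ is upper triangular with diagonal~$(\psi_i)$. The restrictions of the~$\psi_i$ to inertia define a map to a weight space, whose generic fibre has dimension~$4[F:\Q]$. We use the following form of the ordinary $R=\T$ theorem.

\smallskip
\emph{If~$\rhobar$ is large and ordinarily automorphic over~$KF'$, then every irreducible component through~$\rho$ of this deformation space is finite over weight space, and its points of regular dominant locally algebraic weight are automorphic and ordinary.}
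\smallskip

This is~\cite[Theorem~5.7.14]{BCGP2} together with its proof, which shows after a solvable base change that the ordinary forms on a definite unitary group have full support. For odd~$\ell$ it goes back to~\cite{Geraghty} and~\cite[\S\S8--9]{Thorne}. One returns to~$K$ by solvable descent and the finiteness of restriction maps between deformation rings~\cite[\S\S1.2, 2.2]{BLGGT}.

The theorem requires a regular semisimple element in the image, which each~$H$ contains. For odd~$\ell$ it requires~$\zeta_\ell\notin K$ and an adequate image. For~$\ell=2$ it requires strong residual oddness, which is our condition on~$\langle\ ,\ \rangle_c$, and a nearly adequate image. The latter means that the semisimple elements span~$\ad$, and that~$H^1$ vanishes with trivial and with adjoint coefficients. We check the three cases of Definition~\ref{large}.

In case~(1), irreducibility implies adequacy~\cite[Appendix]{Thorne}. In case~(3), the group~$A_5$ is the one used in~\cite[\S8]{BCGP2}. For the other groups, with~$q$ large, the conjugates of a maximal torus span~$\ad$. Moreover~$H^1(H,\ad)$ is the group of self-extensions of a simple module for the algebraic group~$\SL_4$~\cite{CPSK,Avrunin}, so it is zero.

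In case~(2) the image is not adequate, and one step of the cited proof must be replaced. The semisimple elements do span~$\ad$, since each of its three simple summands contains one. The vanishing of~$H^1(H,\ad)$ is used only in choosing Taylor--Wiles primes, to show that
$$H^1\bigl(\Gal(K(\rhobar,\zeta_{3^m})/F),\ad(1)\bigr)=0.$$
We verify this directly, writing~$F$ for the field after base change. As a $G_F$-module, $\ad=\mf{sp}_4\oplus(\mf{gl}_4/\mf{sp}_4)\otimes\delta$. The only quadratic extension of~$F$ in~$F(\rhobar,\zeta_{3^m})$ is~$F(\zeta_3)\neq K$. So the Galois group has a central involution acting by~$-1$ on the second summand, which therefore has no cohomology. For the first summand use inflation--restriction and~$H^0(H,\mf{sp}_4)=H^1(H,\mf{sp}_4)=0$, which hold because~$\Sp_4(\F_3)$ is enormous~\cite[\S7.5]{BCGP}.

\subsection{Finding a Hida family}
The dual of the ordinary part of~$(\widetilde H^d_{\mf m})^{N_0}$ is finite free over the Iwasawa algebra~$\Lambda$ of a small open subgroup of~$T_0$. Invert~$\ell$. When proving part~(2), also pass to the isotypic part of the Steinberg representation of~$\GL_4(k_v)$ at each~$v\mid\ell'$. An irreducible Iwahori-spherical representation contains this type if and only if it has a Whittaker model~\cite{BM}.

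Let~$\T$ be the $\Lambda[1/\ell]$-algebra of endomorphisms generated by the spherical Hecke operators, the Bernstein centres at the split places not above~$\ell$, the group~$T(\Q_\ell)$, and the centre of~$G(\A_f)$. These act semisimply at finite level, so~$\T$ is reduced. By~\cite{Mok} and local-global compatibility~\cite[\S2.1]{BLGGT}, there is a representation~$\rho_{\T}:G_K\to\GL_4(\T)$ which matches these operators and satisfies~\eqref{ord}.

\begin{lemma}\label{hida}
For a suitable tame level, $\rho$ comes from a point~$\theta$ of~$\T$ with~$h=\lambda$.
\end{lemma}

\begin{proof}
As~$\rho$ is distinguished, the completed local ring at~$\rho$ of the space in~\S\ref{regular} classifies polarized deformations with an invariant flag at each place above~$\ell$. A Borel subalgebra of~$\mf{gl}_4$ has dimension~$10$. The $c$-invariants in~$\ad\rho$ have dimension~$6$, because~$\langle\ ,\ \rangle_c$ is symmetric. Also~$H^0(G_F,\ad\rho(1))=0$. The Euler characteristic formulas show that this ring has dimension at least~$(10-6)[F:\Q]$.

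By~\S\ref{regular}, some component through~$\rho$ is therefore finite and surjective over a component of weight space, and its ordinary automorphic points of regular weight are Zariski dense. They descend to~$\mathrm U(2,2)$, with discrete series at infinity~\cite{Mok}, and we extend them to~$G$ with weight zero on~$\mathbf G_m$. Away from~$\ell$, the semisimplified restrictions to inertia are constant on the component. So the local components lie in finitely many Bernstein components, and one tame level serves for all the points. In part~(2), the components above~$\ell'$ are Iwahori-spherical and have Whittaker models. Thus all these points come from~$\T$. Since~$\T$ is finite over~$\Lambda[1/\ell]$, so does every point of their closure.
\end{proof}

Let~$\widehat\T$ and~$\widehat\Lambda$ be the completions at~$\theta$. Let~$E\subset\Pi^{N_0}$ be the generalized $\theta$-eigenspace, taken in the Steinberg part for~(2). Ordinary vectors which are finite under~$T(\Q_\ell)$ come from principal series~\cite{Ord}, so they are locally analytic. Hence~$E$ is obtained by extending scalars from the continuous dual of a faithful $\widehat\T$-module~$P$ which is finite free over~$\widehat\Lambda$. In particular~$E$ is nonzero and $\widehat\Lambda$-divisible.

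\subsection{Determining the Galois action}
Let~$\rho^\tau$ be the representation of~$G_{\widetilde K}$ obtained from~$\rho_{\widehat\T}$ through~$\tau$. Consider the congruence relation~\cite{Wedhorn} at primes split in~$\widetilde K$. With Chebotarev's theorem, it shows that each~$g\in G_{\widetilde K}$, acting on~$P$, is killed by the characteristic polynomial of~$r(g)$, where
$$r=\eta\otimes\bigotimes_\tau\wedge^2\rho^\tau.$$
Here~$\eta$ is a $\widehat\T$-valued character determined by the central character. Note that~$r^\vee$ has the same form.

\begin{lemma}\label{tensor}
As a representation of an open subgroup~$\Gamma\subset G_{\widetilde K}$, the module~$P$ is the tensor product over~$\widehat\T$ of~$r$ and a module with trivial action.
\end{lemma}

\begin{proof}
Let~$\mf q$ be a prime of~$\widehat\T$ above a prime~$\mf p$ of~$\widehat\Lambda$ of height at most one. Each~$\rho^\tau$ is strongly irreducible modulo~$\mf q$, because~$\rho$ is. Its derived connected monodromy group is then~$\SL_4$, $\Sp_4$, $\mathrm{SO}_4$ or~$\mathrm{Sym}^3\SL_2$, independently of~$\tau$. Up to a sign and a shift, the Sen weights of~$\rho^\tau$ are the~$h_{\tau,i}$. In the last three cases they satisfy a linear relation for every~$\tau$, so~$\mf p$ would have height at least~$[F:\Q]\ge2$. If~$\ad\rho^\tau$ and~$\ad\rho^{\tau'}$ agreed on an open subgroup for some~$\tau\ne\tau'$, the Sen weights would force height at least three. By Goursat's lemma, the joint monodromy group modulo~$\mf q$ contains~$\prod_\tau\SL_4$. So~$r$ is strongly irreducible modulo~$\mf q$, and is minuscule.

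Suppose first that~$\mf q$ is minimal. We follow an argument of Nekov\'a\v r~\cite{Nekovar}. Let~$\mathcal G$ be the connected monodromy group of~$P_{\mf q}\oplus r_{\mf q}$ over an algebraic closure. By the congruence relation, the weights of~$P_{\mf q}$ are among those of~$r_{\mf q}$. A general element of~$\mathcal G$ has distinct eigenvalues on~$r_{\mf q}$, so it is semisimple. Hence zero is not a weight of the Lie algebra of the unipotent radical. But the weights of this Lie algebra are differences of weights of~$r_{\mf q}$, so they lie in the root lattice of a Levi subgroup. A nonzero representation with such weights has the weight zero. Thus~$\mathcal G$ is reductive, and comparing highest weights shows that~$P_{\mf q}$ is a sum of copies of~$r_{\mf q}$.

For a small~$\Gamma$, it follows that~$\widehat\T[\Gamma]$ acts on~$P$ through its image in~$\End_{\widehat\T}(r)$. By the first paragraph and Nakayama's lemma, this image is everything after localizing at any~$\mf p$ of height one. Since~$P$ is free over the regular ring~$\widehat\Lambda$, we have~$P=\bigcap_{\mf p}P_{\mf p}$. So~$\End_{\widehat\T}(r)$ preserves~$P$, and the lemma follows by Morita equivalence.
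\end{proof}

\begin{prop}\label{classical}
The eigenvalues~$\theta$ of the operators away from~$\ell$ occur in some~$H^i(\omega)$. In case~(2) they occur in the Steinberg part.
\end{prop}

\begin{proof}
By Lemma~\ref{tensor}, $E=r^\vee\otimes Q$, where~$Q\ne0$ and every element of~$Q$ is killed by a power of~$\ker\theta$. Let~$\Theta_\tau$ be the Sen operator of~$\rho^\tau$, normalized to have eigenvalues~$h_{\tau,i}$. By~(b), after interchanging the two blocks of~$\mf l$ if necessary, we have on~$E$
$$\sum_\tau(x_{\tau,1}+x_{\tau,2})=\sum_\tau\Theta_\tau+\gamma,$$
where~$\gamma\in\widehat\T\widehat\otimes\C_\ell$ and~$\Theta_\tau$ acts on~$\wedge^2\rho^\tau$ as a derivation.

As~$E$ is divisible, identities between operators can be checked on its dual over the fraction field of~$\widehat\Lambda$. The actions of~$Z(\mf g)$ through~$h$ and~$x$ agree. So over this field~$Z(\mf l)$ acts semisimply, through characters indexed by tuples~$I=(I_\tau)$ of two-element subsets of~$\{1,2,3,4\}$. The left side takes the distinct values~$h_I=\sum_\tau\sum_{i\in I_\tau}h_{\tau,i}$ on these characters. All the~$h_I$ occur as eigenvalues of~$\sum\Theta_\tau$ on each generalized eigenspace of~$\gamma$. A nonzero translation cannot preserve a finite set, and both sums are semisimple, so~$\gamma=0$. Hence~$Z(\mf l)$ acts through the character~$I$ on the $h_I$-eigenspace of~$\sum\Theta_\tau$.

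Over~$\widehat\T\widehat\otimes\C_\ell$, split~$\rho^\tau$ into free modules~$D_\tau^\pm$ of rank two, according to the residual eigenvalue~$\pm\frac12$ of~$\Theta_\tau$. The summand of~$E$ where~$Z(\mf l)$ has generalized character~$\kappa$ is
$$E'=\bigotimes_\tau(D_\tau^+\otimes D_\tau^-)\otimes Q.$$
The inclusion~$Z(\mf l)\subset\C_\ell[x]$ is \'etale at~$\kappa$. So Lemma~\ref{slope} and averaging over~$N_0$ make~$E'$ a direct summand of~$Y[\mf a^\infty]$, with~$h$ shifted by~$o-\lambda$. It suffices, by Theorem~\ref{compare}, to show that~$\cT(E')$ is not exact.

The factors~$D=D^\pm_\tau$ correspond to the quadruples in~\eqref{factor}. By what we have just proved, $x'$ acts as the centred operator~$\Theta_\tau$ on~$D$, while~$x''=h'+h''-x'$ and~$x_0=h_0$. Because~$\rho$ is distinguished, the ordinary flag exists over~$\widehat\T$. So~$D$ has a basis~$e_1,e_2$ in which, up to exchanging~$h'$ and~$h''$,
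$$x'=\begin{pmatrix}h'&b\\0&h''\end{pmatrix}.$$
Because~$\rho$ is Hodge--Tate, $b$ vanishes at~$\theta$. The periodic complex on~$D$ with maps~$x'-h'$ and~$x'-h''$ is obtained by reducing the degrees modulo two in
$$\langle e_2\rangle\longrightarrow D\longrightarrow\langle e_1\rangle,$$
which is the Koszul complex on~$b$ and~$h'-h''$. Take the tensor product of all these complexes and~$Q$. Its~$H^0$ contains~$Q[\ker\theta]\ne0$.

In each remaining product~$a_ib_i$, the first factor is zero on~$E'$ and the second is locally nilpotent. Including such a product forms the cone of a locally nilpotent operator, up to shift. Such an operator is not bijective on a nonzero module, so the cohomology remains nonzero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lift}]
Coherent cohomology is computed by automorphic forms~\cite{Su}. So Proposition~\ref{classical} gives an automorphic representation of~$G$ with eigenvalues~$\theta$ and infinitesimal character~$\lambda$. Base change~\cite{Mok} of its cuspidal support proves~(1).

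For~(2), consider the representation of~$\prod_{v\mid\ell'}\GL_4(F_v)$ generated by an eigenclass in the Steinberg part. It has a constituent with a Whittaker model and with the supercuspidal support prescribed by~$M$. There is only one such representation. By purity, it corresponds to the Weil--Deligne representations of~$M$.

Now use the notation of~\S\ref{sec:classical} at the prime~$\ell'$, with~$\mf m$ attached to~$\rhobar_{M,\ell'}$. The ordinary flag of~$\rho_{M,\ell'}$ orders the Frobenius eigenvalues compatibly with monodromy. It therefore gives an Iwahori-fixed $U$-eigenvector in this constituent. If~$a$ is its eigenvalue, the equality of the Newton and Hodge polygons says that~$\alpha_0=a\cdot(\lambda-\varrho)(u)$ is a unit. Put~$\alpha=a\cdot(o-\varrho)(u)$. By Theorem~\ref{compare}, $U-\alpha$ is not bijective on the $N_0$-invariants in the cohomology of~$R\Gamma_t\cT(Y)$, so it is not bijective on~$Y_1$. By Lemma~\ref{slope}, $U$ has the unit eigenvalue~$\alpha_0$ on~$\Pi^{N_0}$.

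Thus the ordinary part of~$\widetilde H^d_{\mf m}$ is nonzero, and so is the ordinary part at some finite level. The latter is torsion-free and interior. It yields an ordinary cohomological representation, whose base change to~$\GL_4(\A_K)$ is cuspidal because~$\rhobar_{M,\ell'}$ is irreducible.
\end{proof}

\section{Constructing cyclic covers}\label{sec:covers}

After a quadratic twist of~$C$, which does not affect our theorems, there is a point~$R\in C(F)$. Write~$P\mapsto\overline P$ for the hyperelliptic involution. Let~$p$ be a prime, sufficiently large in terms of~$C$, such that
\begin{itemize}
\item[$(*)$] at each place above~$p$, the Jacobian~$J$ has good ordinary reduction, and the ratio of the two unit roots of Frobenius is not a root of unity.
\end{itemize}
Let~$2$, $3$ and~$p$ split in~$K_0=\Q(\sqrt\Delta)$. In this section and the next we adjoin~$\zeta_p+\zeta_p^{-1}$ to~$F$. Put~$n=2p$ and~$D=\Delta(\zeta_p-\zeta_p^{-1})^2$, which is totally positive.

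Let~$\overline S$ be the surface of triples~$(P,Q,z)$ with~$P,Q\in C-\{R\}$, $z\in J$ and~$nz=[P-Q]$. It is \'etale over~$C\times C$. Let~$S$ be the open set where~$P\neq Q$. The map~$S\to J$ has degree two, with involution~$(P,Q,z)\mapsto(\overline Q,\overline P,z)$.

The line bundle~$z$, rigidified at~$R$, defines a $\mu_n$-cover~$X\to C$ which is totally ramified at~$P$ and~$Q$ and \'etale elsewhere. The involution~$(P,Q,z)\mapsto(Q,P,-z)$ inverts this torsor. Twisting by it over~$F(\sqrt D)$ gives a surface~$S_D$ over the quadratic twist~$J_D$. It carries covers of~$C$ with group~$\mu_n\otimes\delta_{F(\sqrt D)/F}\simeq\Z/n\otimes\delta$. Fix characters~$\chi_2$, $\chi_p$ and~$\chi_{2p}=\chi_2\chi_p$ of the indicated orders, and let~$M_m$ be the $\chi_m$-part of~$H^1(X)$.

\begin{lemma}\label{cong}
At a point of~$S_D(F)$, each~$M_m$ is a system, and~$M_2$ comes from a principally polarized abelian surface over~$F$. The congruences~\eqref{chain} hold up to semisimplification.
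\end{lemma}

\begin{proof}
The local monodromies at~$P$ and~$Q$ are inverse. So each nontrivial eigensheaf of~$\cO_X$ on~$C$ has degree~$-1$, and has~$h^1=2$. The abelian surface is the Prym variety of the double cover.

We have~$M_m=H^1_c(C-\{P,Q\},\chi_m)$, and the other~$H^i_c$ vanish. The class of~$R\Gamma_c$ modulo~$\ell$ in the Grothendieck group depends only on the reduction of the local system. This proves the first two congruences. It also gives~$M_p\equiv H^1(C)+H^0(\{P,Q\})-1-\varepsilon^{-1}$ modulo~$p$. On~$G_K$, the character of~$F(\sqrt D)$ is~$\varepsilon^{-1}$ modulo~$p$, so the last three terms cancel.
\end{proof}

\begin{lemma}\label{mono}
The Zariski closure of the geometric monodromy group of each~$M_m$ over~$S$ contains~$\Sp_4$. Modulo an odd prime~$\ell$, the monodromy group of~$M_2$ is~$\Sp_4(\F_\ell)$. Modulo~$2$, that of~$M_p$ has derived group~$\SL_4(\F_q)$ or~$\SU_4(\F_q)$, where~$\F_q=\F_2(\zeta_p+\zeta_p^{-1})$.
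\end{lemma}

\begin{proof}
Take as base point the cover obtained by slitting~$n$ copies of~$C$ along a short arc from~$P$ to~$Q$ and gluing them cyclically. Loops avoiding the slit identify~$H_1(X)$ with~$H_1(C)\otimes\Z[\Z/n]$. Let~$\zeta$ be the value of~$\chi_m$ on a generator, and put~$\nu=2-\zeta-\zeta^{-1}$.

For any arc from~$P$ to~$Q$, the Dehn twist about the boundary of a neighbourhood of the arc is the monodromy of a loop in~$S$. A lift of this boundary runs along the arc on one sheet and returns on the next. If the arc goes once around a simple loop~$\alpha$, the lift has class~$(1-\zeta)\alpha$. By the Picard--Lefschetz formula, the monodromy group contains
$$T_\alpha:v\mapsto v+\nu\langle v,\alpha\rangle\alpha$$
for every primitive~$\alpha\in H_1(C,\Z)$. This proves the first two claims, since~$\nu=4$ for~$m=2$.

Now let~$m=p$ and work modulo~$2$. If~$\langle\alpha,\beta\rangle=1$, then on the plane they span~$T_\alpha T_\beta$ has trace~$\nu^2$, and~$T_\alpha T_\beta T_{\alpha+\beta}$ has trace~$\nu^2(1+\nu)\ne0$. So these three involutions generate an irreducible group which is not dihedral. By Dickson's classification it is~$\SL_2(\F_q)$. Varying the plane, we obtain~$\Sp_4(\F_q)$.

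Next take~$\alpha$ and~$\beta$ on disjoint handles. Consider an arc which goes around~$\alpha$, crosses the slit, and goes around~$\beta$. It gives the unitary transvection along~$\alpha+\zeta^{\pm1}\beta$. The whole monodromy group lies in the unitary group of the intersection form, which is~$\GL_4(\F_q)$ or~$\mathrm U_4(\F_q)$. The unipotent radical of the stabilizer of the plane spanned by~$\alpha$ and~$\beta$ is the space of Hermitian $2\times2$ matrices. We already have the hyperplane of symmetric matrices, and the new transvection lies outside it. Since~$\GL_2(\F_q)\subset\Sp_4(\F_q)$ acts on the quotient by the determinant, we obtain the whole radical. It and its opposite generate the special unitary group.
\end{proof}

\subsection{Checking the local conditions}
Let~$k$ be~$\R$, or a finite extension of a completion of~$F$ above~$\ell\in\{2,3,p\}$ which contains~$\zeta_{3p}$. Then~$D$ is a square in~$k$, so~$S_D=S$ over~$k$. Call~$s\in S(k)$ \emph{good} in the following cases.
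\begin{itemize}
\item $k=\R$, and~$\langle\ ,\ \rangle_c$ is not alternating on~$M_p$ modulo~$2$.
\item $k$ is $\ell$-adic, and~$M_m$ and its conjugate are semistable, ordinary and distinguished. We ask this for all~$m$ if~$\ell=p$, for~$m=2$ if~$\ell=3$, and for~$m=p,2p$ if~$\ell=2$.
\end{itemize}
Call~$z\in J(k)$ \emph{good} if every point of some neighbourhood of~$z$ has two preimages in~$S(k)$, both good.

We look near a boundary point~$s_0=(P_0,P_0,z_0)$, where~$z_0\in J[n]$. In a coordinate~$t$ near~$P_0$, the cover is~$y^n=(\text{unit})\cdot(t-t(P))/(t-t(Q))$. This extends to a family of stable curves. The fibre at~$s_0$ is the union of the \'etale cover of~$C$ defined by~$z_0$ and a rational curve, which meets it in the~$n$ points above~$P_0$.

The map~$(P,Q)\mapsto P-Q$ to the blow-up of~$J$ at zero is \'etale at~$(P_0,P_0)$ if~$P_0\neq\overline P_0$. So the points of~$S(k)$ near~$s_0$ correspond to the points~$z_0+y$, where~$y\ne0$ is small and its direction is close to the tangent direction of~$C$ at~$P_0$.

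\begin{lemma}\label{real}
Every component of~$J(\R)$ contains a good point.
\end{lemma}

\begin{proof}
The component contains a point~$z_0\in J[n]$ of order divisible by~$p$. Take a general~$P_0\in C(\R)$. On the two real sides of the divisor~$P=Q$ at~$s_0$, the complex conjugations differ by the local monodromy. For the cover of degree~$p$, the fibre at~$s_0$ has two components meeting in~$p$ nodes. So the local monodromy on~$M_p$ is a transvection which is nontrivial modulo~$2$. The two forms~$\langle\ ,\ \rangle_c$ therefore differ modulo~$2$ by a form of rank one, and they cannot both be alternating. The other preimage of the same~$z$ gives the conjugate system, up to twist.
\end{proof}

Now let~$k$ be $\ell$-adic. If~$\ell=p$, call only~$z_0=0$ \emph{admissible}. Otherwise, put~$m=p$ if~$\ell=2$ and~$m=2$ if~$\ell=3$. Call a point~$z_0$ of order~$m$ \emph{admissible} if its \'etale cover~$C_0\to C$ of degree~$m$ has one of the following properties over~$\overline k$.
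\begin{enumerate}
\item[(A)] The Prym variety has good ordinary reduction.
\item[(B)] The Prym variety has toric reduction, and some component of the stable reduction of~$C$ has irreducible preimage.
\end{enumerate}

\begin{lemma}\label{local}
Let~$k$ contain a sufficiently large fixed field, and let~$z_0$ be admissible. Then there is a non-Weierstrass point~$P_0\in C(k)$ such that~$z_0+y$ is good for all small~$y\neq0$ with direction close to that of~$P_0$.
\end{lemma}

\begin{proof}
We may assume that the \'etale covers defined by~$J[n]$ have split semistable reduction, and that their fibres above~$\overline R$ are split. The moduli stack of stable curves is proper, so the stable reduction of~$X_s$, with its actions of~$G_k$ and~$\Z/n$, is locally constant in~$s\in\overline S(k)$. We can therefore compute the semisimplified Weil--Deligne representations at~$s_0$. If such a representation is unramified with slopes~$0,0,1,1$, then the Galois representation is semistable and ordinary.

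If~$z_0=0$, every character gives~$H^1(C)$, and we conclude by~$(*)$. Otherwise, the relevant characters give
$$H^1(C,\chi_0)\oplus\psi\oplus\psi(-1),$$
where~$\chi_0$ is a nontrivial character of~$C_0/C$ and~$\psi$ is its stalk at~$P_0$. If~$P_0$ has smooth reduction, then~$\psi$ is unramified of finite order. In case~(A), the eigenvalues on~$H^1(C,\chi_0)$ have slopes~$0,1$ and weight one, so all four eigenvalues are distinct. In case~(B), $H^1(C,\chi_0)$ gives~$1\oplus1(-1)$, and we need~$\psi\ne1$. If the residue field is large, Chebotarev's theorem on the given component provides such a~$P_0$. The stalk at~$\overline P_0$ is~$\psi^{-1}$, so the other preimage is also good.
\end{proof}

\begin{lemma}\label{admissible}
Let~$\ell=2$ or~$3$, and let~$\mathcal C$ be the stable reduction of~$C$, with dual graph~$\Gamma$.
\begin{enumerate}
\item If~$\mathcal C$ is smooth, an admissible point exists.
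\item Suppose that~$\mathcal C$ has a component of geometric genus one. A point of~$\Pic^0(\mathcal C)[m]$ is admissible if it is nonzero on the normalization of each such component.
\item Suppose that all components are rational. A point of~$J[m]$ is admissible if its image in~$H_1(\Gamma,\Z/m)$ is a nonzero multiple of a simple cycle.
\end{enumerate}
\end{lemma}

\begin{proof}
For~$\ell=2$, part~(1) is Raynaud's theorem that a curve has a cyclic \'etale cover of any large prime degree with ordinary Prym variety~\cite[Th\'eor\`eme~4.3.1]{Raynaud}. For~$\ell=3$, the Prym varieties are the double covers of the line branched at four of the six branch points. Put three of these at~$0,1,\infty$. The only supersingular choice for the fourth is~$-1$, so there is an ordinary choice.

In~(2), the cover of~$\mathcal C$ is \'etale, and it is connected over each component of genus one. In~(3), it is ramified exactly at the nodes on the cycle, hence at zero or two points of each normalized component. In both cases the sum of the genera of the components does not increase. So~(B) holds.
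\end{proof}

\section{Finding a solvable point}\label{sec:point}

\begin{prop}\label{point}
Let~$F^{\mathrm{av}}/F$ be a finite Galois extension containing~$K$. There are a solvable totally real extension~$F'/F$, linearly disjoint from~$F^{\mathrm{av}}$, and a point~$s\in S_D(F')$ with the following properties.
\begin{enumerate}
\item The point~$s$ is good at every place above~$2$, $3$, $p$ and~$\infty$.
\item For~$\ell=2,3,p$, each~$\rho_{M_m,\ell}$ is strongly irreducible.
\item The images of~$\rhobar_{M_2,3}$, $\rhobar_{M_2,p}$ and~$\rhobar_{M_p,2}$ normalize the perfect groups of Lemma~\ref{mono}, and contain them even over~$F'F^{\mathrm{av}}$.
\end{enumerate}
\end{prop}

By~\cite[Lemma~4.1.2]{CHT}, we may first enlarge~$F$ so that its completions above~$2$, $3$ and~$p$ contain any given fields. We make them large enough for Lemmas~\ref{local} and~\ref{reach}, and so that the Weierstrass points are rational. Let~$\mathcal S$ be the set of places above~$2,3,p,\infty$. In this section~$C$ and~$J$ denote the twists by~$D$, which changes nothing at the places of~$\mathcal S$.

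From now on we only extend~$F$ by solvable extensions in which~$\mathcal S$ splits completely. Each one is obtained by specializing a geometrically connected Galois cover of affine space, at a point chosen by weak approximation. By Hilbert irreducibility~\cite[Chapter~3]{Serre}, they can be taken linearly disjoint from~$F^{\mathrm{av}}$.

Choosing an abscissa in~$F$ gives a quadratic point~$P$ of~$C$, but it determines~$P-\overline P$ locally only up to sign. The next definition allows for this. A \emph{move} at~$v$ is a point in the closure of
$$\{a(P-\overline P):a\in2\Z,\ P\in C(F_v)\}\subset J(F_v).$$
Define inductively that~$\Omega\subset J(F_v)$ is \emph{reachable} from~$z$ if either~$z\in\Omega$, or there is a move~$y$ such that~$\Omega$ is reachable from both~$z+y$ and~$z-y$.

\begin{lemma}\label{reach}
At a real place, every nonempty open subset of the component of~$z$ is reachable from~$z$. At a place above~$2$, with~$F_v$ large enough, the set of admissible points is reachable from zero.
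\end{lemma}

\begin{proof}
For a very general real~$P$, the even multiples of~$P-\overline P$ are dense in~$J(\R)^\circ$, because no nonzero holomorphic differential vanishes along an arc. So every point of~$J(\R)^\circ$ is a move. Translate so that~$z=0$. Let~$\Omega_r$ be the set of~$y\in J(\R)^\circ$ such that~$2^ry$ is a sum of~$2^r$ elements of~$\Omega$. Every point of~$\Omega_r$ is a midpoint of two points of~$\Omega_{r-1}$, and~$\Omega_r=J(\R)^\circ$ for large~$r$.

Let~$v\mid2$. The $p$-primary component of any~$P-\overline P$ is a move. In cases~(1) and~(2) of Lemma~\ref{admissible}, let~$Z$ be a component of positive geometric genus. It is stable under the involution, and~$J_Z=\Pic^0(Z)$ is a direct factor of~$\Pic^0(\mathcal C)$. Apply Chebotarev's theorem to the pullback of the Lang isogeny to the smooth locus of~$Z$. Over a large residue extension of degree prime to~$p$, it shows that the $p$-primary component of~$P-P_*$ takes every value, for a fixed base point~$P_*$. The same holds for~$P-\overline P=2(P-P_*)+(P_*-\overline P_*)$. So every point of~$J_Z[p]$ is a move. One move for each~$Z$ reaches an admissible point, whatever the signs.

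In case~(3), let~$k_0$ be a field of split stable reduction with a point on each component, chosen before~$p$. As~$p$ is large, $J(k_0)$ has no $p$-torsion. Let~$k=k_0(\varpi^{1/p})$ for a uniformizer~$\varpi$. The $p$-primary part of~$J(k)$ is then that of the component group. It maps isomorphically to the plane~$H_1(\Gamma,\F_p)$, which the monodromy pairing identifies with~$H^1(\Gamma,\F_p)$. If~$P\in C(k)$ lies one step along an edge~$e$, then~$P-\overline P$ gives twice the class dual to~$e$. These classes span the plane. So there are two distinct lines~$L,L'$ consisting of moves.

If~$L$ is spanned by a simple cycle, we are done. Otherwise, make a nonzero move in~$L'$. We arrive on a nonzero coset of~$L$. It meets the lines of two simple cycles in distinct admissible points. Identify the coset with~$\F_p$ so that these are~$0$ and~$1$. Repeated midpoints give every~$j/2^r$ with~$0\le j\le2^r$, and hence all of~$\F_p$.
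\end{proof}

\begin{lemma}\label{game}
Let~$z\in J(F)$. For each~$v\in\mathcal S$, let~$\Omega_v$ be an open set reachable from~$z$. After extending~$F$ as above, there is a point of~$J(F)$ which lies in~$\Omega_v$ at all places above each~$v$.
\end{lemma}

\begin{proof}
Fix one place and one move~$y$ at it. We claim that there is a quadratic point~$a(P-\overline P)$ which is close to~$\pm y$ above this place and close to zero above the rest of~$\mathcal S$. At the other finite places, take~$P$ close to a Weierstrass point, so that all multiples of~$P-\overline P$ are small. If the given place is finite, it imposes only a congruence condition on~$a$. At the real places take very general local points, and choose~$a$ in its congruence class by Kronecker's theorem. Then approximate the abscissas of the local points. This proves the claim.

Do this for the first move at every place, and add all the resulting points to~$z$. Over the compositum, each~$\Omega_v$ that has not been reached is reachable in fewer moves. We conclude by induction.
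\end{proof}

\begin{proof}[Proof of Proposition~\ref{point}]
For each finite~$v\in\mathcal S$ and each admissible~$z_0$, choose~$P_0$ as in Lemma~\ref{local}. Since~$\zeta_3\in F_v$, the pencil~$|3P_0|$ has members~$E_1+E_2+E_3$ consisting of distinct rational points arbitrarily close to~$P_0$. Fix one for which all the points~$z_0\pm(E_i-P_0)$ are good. They remain good under small perturbations.

We first find~$z\in J(F)$ which is very close to an admissible point at each finite place of~$\mathcal S$. Start with a difference of two quadratic points that are close to prescribed Weierstrass points. This can be made close to an admissible $2$-torsion point above~$3$, and close to zero above~$2$ and~$p$. Then apply Lemmas~\ref{reach} and~\ref{game}.

Next choose a quadratic point~$R'$ close to the corresponding~$P_0$ or~$\overline P_0$ at each of these places. By the same two lemmas, there is a divisor class~$\mf d$ of degree three which is close to~$3R'$ at these places, and which is a sum of three distinct real points at each real place. We may avoid the finitely many classes whose pencils are cyclic covers, so that the Galois closure of the pencil is geometrically connected. Choose a member of~$|\mf d|\simeq\mathbf P^1$ close to all these local split divisors, and let~$E$ be one of its points. Its splitting field is solvable and split at~$\mathcal S$. Then~$z+E-R'$ is good at every finite place of~$\mathcal S$. By Lemmas~\ref{real}, \ref{reach} and~\ref{game}, we obtain a point~$z_1$ which is good at every place of~$\mathcal S$.

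It remains to make the point general. For an even~$a\neq0$, pull back~$S_D\to J$ along
$$C\times C\to J,\qquad(P_1,P_2)\mapsto z_1+a(P_1-\overline P_1)+a(P_2-\overline P_2),$$
and call the result~$S'$. The displayed map has irreducible branch divisor. The branch divisor of~$S_D\to J$ is the preimage under~$n$ of the curve~$\{P-\overline P\}$. It is reducible, since the preimage of that curve under~$2$ consists of sixteen theta divisors. So, over a dense open set, $S'$ is geometrically irreducible.

Geometrically, $S'\to S_D$ is a tower of abelian covers. So the monodromy over~$S'$ still contains the perfect groups of Lemma~\ref{mono}, and is strongly irreducible. The abscissas of~$P_1$ and~$P_2$ present~$S'$ as a tower of three double covers of the plane. As in Lemma~\ref{game}, we can choose~$a$ and local points so that both terms added to~$z_1$ are small at every place of~$\mathcal S$. Now apply Hilbert irreducibility with weak approximation, also in its form for $\ell$-adic Lie groups~\cite[\S10.6]{SerreMW}. It gives a point of the plane whose fibre is the required~$(F',s)$.
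\end{proof}

\section{Switching primes}

\begin{lemma}\label{generic}
Suppose that~$\rhobar(G_K)$ normalizes one of the groups~$H$ of Definition~\ref{large}, and that~$\rhobar(G_{\widetilde K})$ contains~$H$. Then~$\rhobar$ is generic. It remains so over any solvable extension.
\end{lemma}

\begin{proof}
Consider the joint projective image of~$G_{\widetilde K(\zeta_\ell)}$ under all the conjugates of~$\rhobar$. It contains a subdirect product of copies of the simple group~$H/Z(H)$, and this is a product of twisted diagonals. Automorphisms of these groups preserve the property of having four distinct eigenvalues. So some element has distinct eigenvalues in every conjugate. Chebotarev's theorem gives the required prime~$r\equiv1\bmod\ell$. The hypothesis is preserved by solvable extensions because~$H$ is perfect.
\end{proof}

The next proposition is the $2$--$3$ switch of~\cite{BCGP2}. Solvable base change is now available, so it needs no local hypotheses.

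\begin{prop}\label{three}
Suppose that~$F\ne\Q$, that~$2$ and~$3$ split in~$K_0$, and that~$\zeta_3\notin K$. Let~$\overline\sigma:G_F\to\GSp_4(\F_3)$ have cyclotomic multiplier, with~$\overline\sigma(G_{\widetilde K})\supset\Sp_4(\F_3)$. Then~$\overline\sigma$ is large and ordinarily automorphic over~$KF'$, for some solvable totally real~$F'/F$.
\end{prop}

\begin{proof}
The moduli space of genus two curves~$C'$ with a Weierstrass point and a symplectic isomorphism~$H^1(C',\F_3)(-1)\simeq\overline\sigma$ is rational~\cite[\S10.2]{BCGP}. Over $2$-adic and $3$-adic fields, choose curves whose Jacobians have good ordinary reduction, with unit roots whose ratio is not a root of unity. After a solvable totally real extension that trivializes the local mod-$3$ representations, they give local points of this space. At the real places take quintics with exactly one real root. These give real points, since~$\GSp_4(\F_3)$ has a single class of involutions with multiplier~$-1$.

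By Hilbert irreducibility, as in~\cite[\S9.4]{BCGP2}, there is a curve~$C'$ close to these local points whose quintic has Galois group~$S_5$, even over~$\widetilde K$. Its discriminant is totally positive. Adjoining the square root of the discriminant gives a field~$F'$ over which the group is~$A_5$. All these extensions can be taken linearly disjoint from~$K(\zeta_3)$.

Put~$M=H^1(C')$. It is strongly irreducible by~\cite{Zarhin} and Faltings's theorem. For~$c=(12)(34)$ and~$v=\{1,5\}$ we have~$\langle v,v\rangle_c=1$. So~$\rhobar_{M,2}$ is large. It is the symmetric cube of a representation with image~$\SL_2(\F_4)$, which has a totally odd icosahedral lift. The odd Artin conjecture, Hida theory and the symmetric cube lift show that it is ordinarily automorphic after a solvable totally real extension; see~\cite[\S8]{BCGP2} and~\cite[\S2]{Gee}. Now apply Theorem~\ref{lift}(2) with~$(\ell,\ell')=(2,3)$.
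\end{proof}

\begin{prop}\label{residual}
Let~$C/F$, $p$ and~$K_0$ be as at the start of~\S\ref{sec:covers}, with~$K_0\not\subset F(\zeta_{3p})$. There is a solvable totally real extension~$F'$ of~$F(\zeta_p+\zeta_p^{-1})$, linearly disjoint over that field from any given finite extension, with the following property. If~$\rhobar_{H^1(C),p}$ is generic over~$K_0F'$, then it is ordinarily automorphic over~$K_0F'$.
\end{prop}

\begin{proof}
Apply Proposition~\ref{point}, with~$F^{\mathrm{av}}$ containing~$\widetilde K(\zeta_{3p})$ and the given extension. Then~$K_0F'$ contains neither~$\zeta_3$ nor~$\zeta_p$. The Galois closure of~$K_0F'$ is solvable over~$\widetilde K$. So, by Lemma~\ref{generic}, the representations~$\rhobar_{M_2,3}$, $\rhobar_{M_2,p}$ and~$\rhobar_{M_p,2}$ are large. Proposition~\ref{three} applies to the first of them. We now use Theorem~\ref{lift}(2) three times, with the congruences of Lemma~\ref{cong}. The local hypotheses hold because~$s$ is good.
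\begin{center}
\begin{tabular}{|l|l|l|l|}
\hline
System & $\ell$ & $\ell'$ & Proved ordinarily automorphic\\
\hline
$M_2$ & $3$ & $p$ & $\rhobar_{M_2,p}\simeq\rhobar_{M_{2p},p}$\\
$M_{2p}$ & $p$ & $2$ & $\rhobar_{M_{2p},2}\simeq\rhobar_{M_p,2}$\\
$M_p$ & $2$ & $p$ & $\rhobar_{M_p,p}\simeq\rhobar_{H^1(C),p}$\\
\hline
\end{tabular}
\end{center}
The last line is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose first that~$F\ne\Q$. By Serre's open image theorem, Chebotarev's theorem and~\cite{Sawin}, infinitely many primes~$p$ satisfy~$(*)$. For large~$p$, the mod-$p$ image contains~$\Sp_4(\F_p)$ over the Galois closure of~$F$. Take any~$K_0\not\subset F(\zeta_{3p})$ in which~$2$, $3$ and~$p$ split. By Lemma~\ref{generic} and Proposition~\ref{residual}, Theorem~\ref{lift}(1) applies to~$H^1(C)$ over~$K=FK_0$, with~$\ell=p$. It gives an isobaric representation~$\pi_K$.

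Let~$\sigma$ be the unitary normalization of~$H^1(C)$. By~\cite[\S9]{BCGP}, $C$ is modular over a totally real Galois extension of~$F$, and over each subfield over which that extension is solvable. Brauer induction, with the theorems of Jacquet--Shalika and Shahidi at~$s=1$, then shows that the partial $L$-functions of~$(\sigma\otimes\sigma^\vee)|_{G_K}$ and of~$\wedge^2\sigma$ have simple poles at~$s=1$. The first is the Rankin--Selberg $L$-function of~$\pi_K$ and its dual. So~$\pi_K$ is cuspidal.

By strong multiplicity one, the~$\pi_K$ are independent of~$p$ and agree over composita. A compatible family of cuspidal representations over infinitely many quadratic extensions descends~\cite[Proposition~3.6.1]{Ramakrishnan}. So there is a cuspidal~$\pi$ over~$F$ whose base change is~$\pi_K$ for all but finitely many of these~$K$.

Given a finite place~$v$, choose~$p$ prime to~$v$, and choose~$K_0$ split at the prime below~$v$. Then the parameter of~$\pi_v$ and the Weil--Deligne representation of~$\sigma$ have the same semisimplification. They are equal, since~$\pi_v$ has a Whittaker model and~$\sigma$ is pure. At infinity, the infinitesimal character and Clozel's purity lemma give two copies of the parameter of the weight two discrete series. Hence~$\Lambda(C,s)=\Lambda(\pi,s-1/2)$. If~$F=\Q$, apply this to all real quadratic fields and descend once more in the same way.

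Finally, the pole of the exterior square $L$-function shows that~$\pi$ is of symplectic type. By~\cite{GT}, it is the transfer of a cuspidal representation of~$\GSp_4(\A_F)$ which is a holomorphic limit of discrete series at each real place. This is a form of parallel weight two.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainQ}]
By Theorem~\ref{main} and~\cite[Theorem~10.2.1]{BCGP2}, one case remains. In it~$\End(J)=\Z$, and over a quadratic field~$F_1$ the endomorphism algebra becomes~$\Q\times\Q$ or a real quadratic field, with connected monodromy of type~$\SL_2\times\SL_2$.

We use the reduction to Serre's conjecture in~\cite[\S10.4]{BCGP2}. Its proof uses one prime~$p$, which may be any member of a set of positive density of primes split in~$F_1$, constructed in~\cite[\S9.2]{BCGP}. It shows that~$J$ is modular if~$H^1(C,\F_p)$ comes from an ordinary cuspidal representation of~$\GSp_4/\Q$ of regular weight and level prime to~$p$. We may take~$p$ large and satisfying~$(*)$, which excludes a set of density zero. The image of~$G_{F_1(\zeta_p)}$ is then~$\SL_2(\F_p)^2$ or~$\SL_2(\F_{p^2})$, and the representation is absolutely irreducible over~$\Q(\zeta_p)$.

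Take~$K_0\not\subset F_1(\zeta_{3p})$, and apply Proposition~\ref{residual} so that~$F_1\not\subset K_0F'(\zeta_p)$. The mod-$p$ representation remains absolutely irreducible over~$K_0F'(\zeta_p)$. It is generic, since it is defined over~$\Q$ and the perfect group above contains an element with distinct eigenvalues. So it is ordinarily automorphic over~$K_0F'$.

At~$p$, no ratio of the diagonal characters of~$H^1(C)$ is cyclotomic, by purity. So its triangular symplectic deformations are smooth over weight space, and there is a nearby crystalline ordinary representation of regular weight. By~\cite[Theorem~A]{FKP}, for large~$p$ there is then a global symplectic lift of~$H^1(C,\F_p)$, with multiplier~$\varepsilon^{-1}$, which is crystalline and ordinary of regular weight. This lift is automorphic over~$K_0F'$ by the ordinary lifting theorem~\cite[Theorem~2.4.1]{BLGGT}. It is automorphic over~$\Q$ by solvable descent, and it comes from~$\GSp_4$ by~\cite{GT}. This is the required representation.
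\end{proof}

\end{document}
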